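\documentclass{amsart}
\usepackage{amssymb,esint,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title[Lavrentiev gap for autonomous integrands]{Lavrentiev gap for autonomous
polyconvex and quasiconvex integrands above the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $d\ge2$ and $d<p<q$ we construct a smooth autonomous polyconvex
integrand with $(p,q)$-growth which has a Lavrentiev gap in a ball with smooth
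Dirichlet data. All maps of finite energy are continuous, and the gap is caused
by an interior point. For quasiconvex integrands we obtain the gap with zero
boundary data. Hence quasiconvexity does not imply $W^{1,p}$-quasiconvexity,
however large $p$ is.
\end{abstract}
\maketitle

\section{Introduction}

Much is now known about the Lavrentiev gap for scalar integrands
$\Phi(x,|\nabla v|)$. The basic example is Zhikov's checkerboard~\cite{Zhi}.
Balci and Surnachev~\cite{BS} determined exactly when this geometry produces a
gap for the double phase integrand $\varphi(t)+a(x)\psi(t)$. The fractal
examples of Balci, Diening and Surnachev~\cite{BDS} show that a gap is possible
even when the lower growth exponent exceeds the dimension, and H\"ast\"o and
Ok~\cite{HO} recently proved the matching density result. All these examples rely
on the dependence of the integrand on~$x$.

This paper is concerned with autonomous functionals
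\begin{equation}\label{eq:F}
 \cF(v)=\int_\Omega W(\nabla v)\,dx,\qquad v\colon\Omega\subset\R^d\to\R^N,
\end{equation}
which satisfy
\begin{equation}\label{eq:growth}
 |F|^p\le W(F)\le C(1+|F|^q),\qquad d<p<q<\infty .
\end{equation}
Since $p>d$, maps of finite energy are H\"older continuous. Given smooth boundary
data $u_0$, we ask whether
\begin{equation}\label{eq:gap}
 \cE_1:=\inf\cF\big(u_0+W^{1,p}_0(\Omega)\big)
 <\inf\cF\big(u_0+W^{1,\infty}_0(\Omega)\big)=:\cE_2
\end{equation}
can occur.

If $W$ is convex, mollification and Jensen's inequality approximate every map in
energy on compact subsets of $\Omega$. For polyconvex $W$ the classical source
of a gap is cavitation~\cite{Ball82}, which needs $p<d$. Cavitation is also
behind the example of Ball and Murat~\cite{BM} of a quasiconvex function that is
not $W^{1,p}$-quasiconvex. Ball~\cite{Ball02} asked, in the setting of
elasticity, whether a gap can occur under growth conditions that force
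continuity. Foss, Hrusa and Mizel~\cite{FHM} found such a gap in the plane. Their
singularity lies on the boundary and the boundary conditions are mixed. A later
example of Almi, Kr\"omer and Molchanova~\cite{AKM} uses a global injectivity
constraint. To our knowledge two questions have remained open for $p>d$, in all
dimensions $d,N\ge2$.
\begin{enumerate}
\item Can an interior singularity produce the gap \eqref{eq:gap} for a
polyconvex integrand?
\item Is every quasiconvex integrand satisfying \eqref{eq:growth} also
$W^{1,p}$-quasiconvex?
\end{enumerate}

Theorem~\ref{thm:poly} answers the first question with yes, and
Theorem~\ref{thm:quasi} answers the second with no. Both hold for every $d\ge2$
and all $d<p<q$, with a suitable $N$. The restrictions $d\ge2$ and $q>p$ cannot be
dropped: for $d=1$ the integrand is convex, and for $q=p$ the functional is
continuous on $W^{1,p}$. For $d=3$ and $q\ge7$ one can take $N=6$. Our integrands
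are not frame indifferent and $N$ is larger than $d$, so we do not settle the
corresponding questions for three-dimensional elasticity.

Our construction resembles the one-point mechanism of~\cite{BS}. There a homogeneous
function has finite energy because its gradient lives in the soft phase, while
the stiff phase prevents smooth functions from reproducing its behaviour at the
origin. We draw the two phases in the space of matrices instead of in $\Omega$.
Up to smoothing, our polyconvex integrand is
\[
 W(F)=|F|^p+a(F/|F|)\,|F|^q ,
\]
where $a\ge0$ vanishes on the gradients of a map $u$ that is homogeneous of
degree $1-\eps$, with $p<d/\eps<q$. We use
solenoidal fields built from the competitor itself, that
is, its $2\times2$ minors. They force a competitor that resembles $u$ at one
scale either to resemble it at the next scale or to pay in the stiff phase. A
Lipschitz map must pay at some scale.

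Several tools come from earlier work. The maps $\Sigma_g$ below are analogues of
the entropies for the eikonal equation~\cite{DKMO}, and the classification in
Lemma~\ref{lem:infinite} is modelled on the kinetic argument of Jabin, Otto and
Perthame~\cite{JOP}. Entropies were turned into a differential inclusion by Lorent
and Peng~\cite{LP}. The use of a null Lagrangian that is positive on differences
follows \v Sver\'ak~\cite{Sv}. The explicit map in Lemma~\ref{lem:finite} and its
null Lagrangian are essentially those used by \v Sver\'ak and Yan~\cite{SY} to
construct non-Lipschitz minimizers of convex functionals. The use of the sharp
maximal function for gradient estimates goes back to Iwaniec~\cite{Iwa}.

\section{Energy and Convexity Conditions}

From now on $d\ge2$, $B_r=B_r(0)$, $\Omega=B_1$, and $\Sph$ is the unit sphere
of $\R^d$. For a set $A$ of finite positive measure we write
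\[
 \|f\|_A:=\Big(\fint_A|f|^2\,dx\Big)^{1/2}.
\]
The rows of $F\in\R^{N\times d}$ are $F_1,\dots,F_N$. A function on
$\R^{J\times d}$ with $J\le N$ is evaluated on the first $J$ rows of $F$.

Let $\cM(F)$ be the vector of all entries and all $2\times2$ minors of $F$. We
call $W$ \emph{polyconvex} if $W=g\circ\cM$ with a finite convex function $g$.
This implies polyconvexity in the usual sense. A continuous function $W\ge0$ is
\emph{$W^{1,r}$-quasiconvex} if
\[
 \fint_\Omega W(F+\nabla w)\,dx\ge W(F)
 \qquad\text{for all $F$ and all $w\in W^{1,r}_0(\Omega;\R^N)$},
\]
and \emph{quasiconvex} if this holds with $r=\infty$.

By a \emph{null Lagrangian} we mean a linear combination $L$ of $2\times2$ minors.
A minor of $\nabla w$ has the form $\nabla w_l\cdot b$, where
$b=\partial_jw_m\,e_i-\partial_iw_m\,e_j$ is solenoidal. Hence for
$w\in W^{1,2}_{\loc}$ and $\chi\in C_0^\infty$
\begin{equation}\label{eq:null}
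 \Big|\int\chi\,L(\nabla w)\,dx\Big|\le C_L\int|\nabla\chi|\,|w|\,|\nabla w|\,dx .
\end{equation}

Let $\varrho_\tau\ge0$ be a radial mollifier on $\R^{N\times d}$ supported in
$\{|F|\le\tau\}$.

\begin{lemma}\label{lem:env}
Let $G\colon\R^{N\times d}\to[0,\infty)$ be continuous.
\begin{enumerate}
\item Let $PG(F):=\inf\int G\,d\nu$, the infimum being taken over finitely
supported probability measures with $\int\cM\,d\nu=\cM(F)$. Then $PG$ is
polyconvex and $0\le PG\le G$.
\item The function
$QG(F):=\inf\{\fint_\Omega G(F+\nabla w)\,dx: w\in W^{1,\infty}_0(\Omega;\R^N)\}$
is continuous and quasiconvex, and $0\le QG\le G$.
\item If $G$ is polyconvex or quasiconvex, then so is $G*\varrho_\tau$, and
$G*\varrho_\tau\ge G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) With $\cM(F)$ replaced by an arbitrary vector, the infimum defines a convex
function $g\ge0$. It is finite on the convex hull of the range of $\cM$. This hull
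is the whole space. Otherwise a nontrivial linear combination of entries and
minors would be bounded from below, which is impossible for a nonconstant harmonic
polynomial.

(2) This is Dacorogna's formula for the quasiconvex envelope,
see~\cite[Chapter~6]{Dac}.

(3) Both classes are preserved by averaging translates, because $\cM(F-F')$ is an
affine function of $\cM(F)$. Their members are convex in each entry and therefore
subharmonic.
\end{proof}

We write $M_rf(x)=\sup_{B\ni x}(\fint_B|f|^r)^{1/r}$ and
$M^\#f(x)=\sup_{B\ni x}\fint_B|f-f_B|$, where $B$ runs over balls and $f_B$ is the
mean value. By the maximal theorem and the Fefferman--Stein inequality~\cite{FS},
for $1\le r<q<\infty$ and $f\in L^q(\R^d)$
\begin{equation}\label{eq:FS}
 \|M_rf\|_{L^q}\le C(d,q,r)\|f\|_{L^q},\qquad
 \|f\|_{L^q}\le C(d,q)\|M^\#f\|_{L^q}.
\end{equation}

\section{Polyconvex integrands of double phase type}

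We first describe the geometry which replaces the checkerboard.

\begin{definition}[Conical setup]
Let $\eps\in(0,1)$ and $V(x):=|x|^{-1-\eps}x$. This is a diffeomorphism of
$\R^d\setminus\{0\}$. Let $\cS$ consist of the constant vector fields and the
fields
\[
 \lambda V(\cdot-y),\qquad\lambda\in\R,\ y\in\R^d .
\]
Let $\cH$ be the space of functions $g\in C^\infty(\R^d\setminus\{0\})$ that are
positively homogeneous of degree $1-\eps$. For $g\in\cH$ put
\[
 \Sigma_g(\eta):=|\eta|\,\nabla g(\eta/|\eta|),\qquad\Sigma_g(0):=0 .
\]
\end{definition}

The map $\Sigma_g$ is Lipschitz and positively $1$-homogeneous, and
$\nabla g=\Sigma_g(V)$.

A \emph{system} is a sequence $u_1,u_2,\dots$ in $\cH$, of length $N_*\le\infty$,
with $u_1=|x|^{1-\eps}/(1-\eps)$. We write $\Sigma_j=\Sigma_{u_j}$. Thus
$\nabla u_1=V$ and $\Sigma_1(\eta)=\eta$. For finite $N\le N_*$ let
$\Sigma^N(\eta)$ be the matrix with rows $\Sigma_1(\eta),\dots,\Sigma_N(\eta)$,
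and let
\[
 D_N(F):=|F-\Sigma^N(F_1)|,\qquad F\in\R^{N\times d}.
\]
The function $D_N$ is Lipschitz, positively $1$-homogeneous and nondecreasing in
$N$. It vanishes on the gradients of $(u_1,\dots,u_N)$.

\begin{definition}
A system is \emph{rigid} if it has the following two properties.
\begin{enumerate}
\item[(R1)] If $B$ is a ball, $\eta\in L^2(B;\R^d)$ and all the fields
$\Sigma_j(\eta)$ are curl free in $B$, then $\eta$ coincides a.e.\ in $B$ with an
element of $\cS$.
\item[(R2)] For every $\tau>0$ there are a finite $N\le N_*$ and a null Lagrangian
$L$ on $\R^{N\times d}$ such that for all $\eta,\eta'\in\R^d$
\[
 |\eta-\eta'|^2\le L\big(\Sigma^N(\eta)-\Sigma^N(\eta')\big)
 +\tau\big(|\eta|^2+|\eta'|^2\big).
\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:rigid}
For all $d\ge2$ and $\eps\in(0,1)$ there is a rigid system. If
\begin{equation}\label{eq:explicit}
 (d+1)(d-2-2\eps)>2\eps^2,
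\end{equation}
there is one of length $d(d+1)/2$.
\end{proposition}

\begin{theorem}[Lavrentiev gap]\label{thm:poly}
Let $d\ge2$ and $d<p<q<\infty$. There exist $N$, a polyconvex function
$W\in C^\infty(\R^{N\times d})$ satisfying \eqref{eq:growth}, and
$u_0\in C^\infty(\overline\Omega;\R^N)$ with the following properties.

The infimum $\cE_1$ is positive and attained. For every
$v\in u_0+W^{1,p}_0(\Omega;\R^N)$ with $\cF(v)\le2\cE_1$ there is a point
$x_*\in\Omega$ such that $\nabla v$ is not in $L^q$ on any neighbourhood of $x_*$.
In particular $\cE_2\ge2\cE_1$.

One can take $N=d(d+1)/2$ if $d\ge5$, if $d=4$ and $q\ge5$, and if $d=3$ and
$q\ge7$.
\end{theorem}

We need four lemmata. The first two prove Proposition~\ref{prop:rigid}.

\begin{lemma}\label{lem:infinite}
Normalize the surface measure on $\Sph$ by
$\int_\Sph(e_1\cdot\omega)_+^{1-\eps}\,d\omega=1$. Let
$a_1=1,a_2,a_3,\dots$ be smooth functions on $\Sph$ that are dense in $C(\Sph)$.
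Then the functions
\[
 u_j(x):=\frac1{1-\eps}\int_\Sph a_j(\omega)\,(x\cdot\omega)_+^{1-\eps}\,d\omega
\]
form a rigid system.
\end{lemma}

\begin{proof}
Near a point other than the origin choose rotations $R(x)$, smooth in $x$, with
$R(x)e_1=x/|x|$. The substitution $\omega\mapsto R(x)\omega$ shows that
$u_j\in\cH$. The normalization gives the required form of $u_1$.

Let $t_+^{-\eps}$ be $t^{-\eps}$ for $t>0$ and $0$ for $t\le0$. Put
\[
 k(\eta,\omega):=\big(V^{-1}(\eta)\cdot\omega\big)_+^{-\eps}\quad(\eta\neq0),
 \qquad k(0,\omega):=0 .
\]
Then $\|k(\eta,\cdot)\|_{L^r(\Sph)}=C_r|\eta|$ for $1\le r<1/\eps$, and
\begin{equation}\label{eq:kinetic}
 \Sigma_j(\eta)=\int_\Sph a_j(\omega)\,k(\eta,\omega)\,\omega\,d\omega .
\end{equation}

\emph{Property} (R1). For $\chi\in C_0^\infty(B)$ and $1\le l,m\le d$ the
integrable function
\[
 \omega\mapsto\int_Bk(\eta(x),\omega)\,
 (\omega_l\partial_m\chi-\omega_m\partial_l\chi)\,dx
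\]
is orthogonal to all $a_j$, so it vanishes a.e. Let $\chi$ run through a countable
dense family. We find that for a.e.\ $\omega$ the function $k(\eta(\cdot),\omega)$
has zero derivatives in the directions orthogonal to $\omega$. As $B$ is convex,
this function depends only on $x\cdot\omega$. The invariant measure on orthonormal
pairs of vectors may be integrated in either order. Hence Fubini's theorem gives,
for a.e.\ $(x,y)\in B\times B$ and a.e.\ unit vector $\omega\perp y-x$,
\begin{equation}\label{eq:twopoint}
 k(\eta(x),\pm\omega)=k(\eta(y),\pm\omega).
\end{equation}
For $d=2$ this means both such unit vectors.

We may assume that $\eta\ne0$ on a set of positive measure, where we put
$\xi=V^{-1}(\eta)$. Take a point $x$ of this set. For a.e.\ $y$ the vector $\xi(x)$
is not parallel to $y-x$, and so $\xi(x)\cdot\omega\ne0$ for a.e.\ unit vector
$\omega\perp y-x$. Then \eqref{eq:twopoint} gives $\eta(y)\ne0$ and
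$\xi(y)\cdot\omega=\xi(x)\cdot\omega$. Thus $\xi$ is defined a.e.\ in $B$, and
$\xi(y)-\xi(x)$ is a multiple of $y-x$ for a.e.\ pair $(x,y)$.

Choose $x'\neq x''$ such that this holds for $(x',x'')$, and for $(x',y)$ and
$(x'',y)$ with a.e.\ $y$. There are $\mu\in\R$ and $b\in\R^d$ such that
$\xi(y)-\mu y-b$ vanishes at $x'$ and $x''$. For a.e.\ $y$ this vector is a
multiple of both $y-x'$ and $y-x''$, so it is zero. Hence
$\eta=V(\mu\,\cdot+b)\in\cS$.

\emph{Property} (R2). Put $h=k(\eta,\cdot)-k(\eta',\cdot)$ and
$X=\Sigma^N(\eta)-\Sigma^N(\eta')$. By \eqref{eq:kinetic},
\begin{align*}
 |\eta-\eta'|^2&=\iint(\omega\cdot\omega')\,h(\omega)h(\omega')\,d\omega\,d\omega',\\
 X_{li}X_{mj}-X_{lj}X_{mi}&=\iint a_l(\omega)a_m(\omega')\,
 (\omega\wedge\omega')_{ij}\,h(\omega)h(\omega')\,d\omega\,d\omega',
\end{align*}
where $(\omega\wedge\omega')_{ij}=\omega_i\omega'_j-\omega_j\omega'_i$. So for any
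functions $g_{ij}$ in the linear span of the products $a_l(\omega)a_m(\omega')$
there are $N$ and a null Lagrangian $L$ with
\[
 L(X)=\iint G(\omega,\omega')h(\omega)h(\omega')\,d\omega\,d\omega',
 \qquad G=\sum_{i<j}g_{ij}\,(\omega\wedge\omega')_{ij}.
\]
This span is dense in $C(\Sph\times\Sph)$. Let the $g_{ij}$ be uniformly close to
\[
 (\omega\cdot\omega')\,\frac{(\omega\wedge\omega')_{ij}}{\beta+|\omega\wedge\omega'|^2},
 \qquad\beta>0,
\]
where $|\omega\wedge\omega'|^2=\sum_{i<j}(\omega\wedge\omega')_{ij}^2$. Fix
$r\in(1,1/\eps)$. Since $\omega\wedge\omega'\neq0$ a.e., by taking $\beta$ small we
can make $G-\omega\cdot\omega'$ as small as we wish in
$L^{r'}(\Sph\times\Sph)$. H\"older's inequality gives
\[
 \big|L(X)-|\eta-\eta'|^2\big|
 \le\|G-\omega\cdot\omega'\|_{L^{r'}}\,C_r^2\,(|\eta|+|\eta'|)^2,
\]
and (R2) follows.
\end{proof}

\begin{lemma}\label{lem:finite}
Assume \eqref{eq:explicit}. Any basis of the span of the functions
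$x_ix_j|x|^{-1-\eps}$, $1\le i,j\le d$, that starts with $u_1$ is a rigid system.
\end{lemma}

\begin{proof}
A linear change of variables in the target preserves null Lagrangians, so we may
compute with the functions $x_ix_j|x|^{-1-\eps}$ themselves. Let $\eta=\rho\omega$
and $\eta'=\rho'\omega'$ with $\rho,\rho'\ge0$ and $\omega,\omega'\in\Sph$. Put
$\zeta=\eta-\eta'$ and $T=\rho\,\omega^{\otimes3}-\rho'\omega'^{\otimes3}$. The
difference $X=\Sigma^N(\eta)-\Sigma^N(\eta')$ has, in row $(i,j)$ and column $k$,
the entry
\[
 X_{ijk}=\delta_{ik}\zeta_j+\delta_{jk}\zeta_i-(1+\eps)T_{ijk}.
\]
Consider the null Lagrangian $L(X)=\sum_{i,j,k}(X_{ijj}X_{ikk}-X_{ijk}X_{ikj})$.
The tensor $T$ is symmetric and $\sum_jT_{ijj}=\zeta_i$. Therefore
\[
 \sum_jX_{ijj}=(d-\eps)\zeta_i,\qquad
 \sum_{i,j,k}X_{ijk}X_{ikj}=\big(d+3-4(1+\eps)\big)|\zeta|^2+(1+\eps)^2|T|^2 .
\]
With $c=\omega\cdot\omega'$ we have $1-c^3\le3(1-c)$, and so
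\[
 |T|^2=(\rho-\rho')^2+2\rho\rho'(1-c^3)\le3|\zeta|^2 .
\]
Hence
\begin{equation}\label{eq:positive}
 L(X)\ge\big((d+1)(d-2-2\eps)-2\eps^2\big)|\zeta|^2 .
\end{equation}
By \eqref{eq:explicit} a multiple of $L$ satisfies (R2), even with $\tau=0$.

To prove (R1), write $\Sigma^N(\eta)=\nabla v$ in $B$ and let $w=v(\cdot+z)-v$
with small $z\in\R^d$. Since $\Sigma^N$ is Lipschitz, \eqref{eq:positive} gives
$|\nabla w|^2\le CL(\nabla w)$. By \eqref{eq:null} with the cut-off function
$\chi^2$,
\[
 \int\chi^2|\nabla w|^2\,dx\le C\int|\nabla\chi|^2|w|^2\,dx\le C|z|^2 .
\]
Thus $\eta\in W^{1,2}_{\loc}(B)$. For $g\in\cH$ the gradient of $\Sigma_g(\eta)$
vanishes a.e.\ on $\{\eta=0\}$. Almost everywhere on $\{\eta\ne0\}$ it equals
\[
 \nabla^2g(\xi)\,Z,\qquad\xi=V^{-1}(\eta),\quad Z=(\nabla V^{-1})(\eta)\,\nabla\eta .
\]
By assumption this matrix is symmetric when $g$ belongs to the span of our system.

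The Hessians of such $g$ at any $\xi\neq0$ fill the space of symmetric matrices.
By rotation and scaling it suffices to check this at $\xi=e_1$. For $i,j\ge2$ the
Hessian of $x_ix_j|x|^{-1-\eps}$ is $e_i\otimes e_j+e_j\otimes e_i$. For
$i=1<j$ it is $-\eps(e_1\otimes e_j+e_j\otimes e_1)$. For $i=j=1$ its $(1,1)$
entry is $-\eps(1-\eps)\ne0$.

Consequently $\nabla^2g(\xi)Z$ is symmetric for every $g\in\cH$, and all the fields
$\Sigma_g(\eta)$ are curl free. Lemma~\ref{lem:infinite} gives $\eta\in\cS$.
\end{proof}

For the rest of the paper we fix $\eps\in(0,1)$ and $s$ with
\begin{equation}\label{eq:param}
 p<\frac d\eps<s<q,
\end{equation}
and we fix a rigid system. Note that $s>2$. In the cases listed at the end of
Theorem~\ref{thm:poly}, inequality \eqref{eq:explicit} holds at $\eps=d/q$. There
we take $\eps$ slightly larger than $d/q$ and use the system of
Lemma~\ref{lem:finite}.

The next lemma shows that finitely many components give approximate rigidity, and
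that the error can be measured by a polyconvex function.

\begin{lemma}\label{lem:approx}
For every $\delta>0$ there are a finite $N\le N_*$, with $N=N_*$ if $N_*<\infty$,
and a constant $C_\delta>0$ with the following property. Put
\[
 E:=\big(P(D_N^2)\big)^{1/2}.
\]
For every ball $B$ and every $v\in W^{1,2}(2B;\R^N)$ there is $\sigma\in\cS$ with
\begin{equation}\label{eq:approx}
 \|\nabla v_1-\sigma\|_B\le\delta\,\|\nabla v_1\|_{2B}+C_\delta\|E(\nabla v)\|_{2B}.
\end{equation}
\end{lemma}

\begin{proof}
Write $F=\Sigma^N(F_1)+R$ with $|R|=D_N(F)$ and use (R2) and Young's inequality.
For every $\tau>0$ we obtain $N(\tau)$, a null Lagrangian $L$ and a constant
$C_\tau$ such that for all $F,F'$
\begin{equation}\label{eq:offcone}
 |F_1-F_1'|^2\le L(F-F')+\tau\big(|F_1|^2+|F_1'|^2\big)
 +C_\tau\big(D_{N(\tau)}(F)^2+D_{N(\tau)}(F')^2\big).
\end{equation}

\emph{Step 1.} We show that for some finite $J\le N_*$ and some $C_1>0$ one can
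always find $\sigma\in\cS$ with
\begin{equation}\label{eq:step1}
 \|\nabla v_1-\sigma\|_B\le\tfrac\delta2\|\nabla v_1\|_{2B}+C_1\|D_J(\nabla v)\|_{2B}.
\end{equation}
By scaling let $B=B_1$. Suppose that for each $i$ the claim fails, with
$J=J_i:=\min\{i,N_*\}$ and $C_1=i$, for a map $v^i$. Put $\eta^i=\nabla v^i_1$.
The choice $\sigma=0$ shows that $\eta^i\neq0$, and by homogeneity we may assume
$\|\eta^i\|_{B_2}=1$. The same choice then gives
$\|D_{J_i}(\nabla v^i)\|_{B_2}\to0$.

For fixed $j$ the gradients $\nabla v^i_j$ are therefore bounded in $L^2(B_2)$.
After subtracting constants and passing to a diagonal subsequence, each component
$v^i_j$ converges in $L^2(B_2)$. Take $\chi\in C_0^\infty(B_2)$ with
$\mathbf 1_{B_1}\le\chi\le1$. Apply \eqref{eq:offcone} to $F=\nabla v^i$ and
$F'=\nabla v^l$, multiply by $\chi$ and integrate. By \eqref{eq:null} the term with
$L$ tends to zero as $i,l\to\infty$. Hence
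\[
 \limsup_{i,l\to\infty}\int_{B_1}|\eta^i-\eta^l|^2\,dx\le2\tau|B_2|
 \qquad\text{for every }\tau>0 .
\]
So $\eta^i\to\eta$ in $L^2(B_1)$, and $\nabla v^i_j\to\Sigma_j(\eta)$ in
$L^2(B_1)$ for every $j$. By (R1), $\eta\in\cS$. This contradicts
$\|\eta^i-\sigma\|_{B_1}>\delta/2$ for all $\sigma\in\cS$.

\emph{Step 2.} Let $\tau\le1/2$ and $\max\{J,N(\tau)\}\le N\le N_*$. Let $\nu$ be
a finitely supported probability measure on $\R^{N\times d}$ with
$\int\cM\,d\nu=\cM(F)$. Put
\[
 \alpha^2=\int|A_1-F_1|^2\,d\nu(A),\qquad\gamma^2=\int D_N^2\,d\nu .
\]
Since $L$ is a quadratic form,
\[
 \iint L(A-A')\,d\nu(A)\,d\nu(A')=2\int L\,d\nu-2L(F)=0 .
\]
Integrating \eqref{eq:offcone} against $\nu\otimes\nu$ gives
$\alpha^2\le\tau(|F_1|^2+\alpha^2)+C_\tau\gamma^2$. Thus
$\alpha^2\le2\tau|F_1|^2+2C_\tau\gamma^2$. On the other hand,
\[
 F_j-\Sigma_j(F_1)=\int\big(A_j-\Sigma_j(A_1)\big)\,d\nu
 +\int\big(\Sigma_j(A_1)-\Sigma_j(F_1)\big)\,d\nu ,
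\]
so $D_J(F)\le\gamma+\operatorname{Lip}(\Sigma^J)\,\alpha$. Choose $\tau$ so small
that $\operatorname{Lip}(\Sigma^J)\sqrt{2\tau}\le\delta/(2C_1)$ and take the
infimum over $\nu$. We get
\[
 D_J(F)\le\frac{\delta}{2C_1}|F_1|+C\,E(F).
\]
Together with \eqref{eq:step1} this proves \eqref{eq:approx}.
\end{proof}

By Lemma~\ref{lem:env} the function $E^2$ is polyconvex and $0\le E\le D_N$. It
will describe the stiff phase.

We now make precise what it means to resemble the singularity at a given scale.
There is $\kappa=\kappa(d,\eps)\in(0,2^{-d})$ such that
\begin{equation}\label{eq:kappa}
 \sigma\in\cS,\quad\|\sigma-V\|_{B_{1/2}}\le2^d\kappa
 \quad\Longrightarrow\quad
 \sigma=\lambda V(\cdot-y)\ \text{ with }\lambda\ge\tfrac12,\ |y|\le\tfrac14 .
\end{equation}
Indeed, let $\sigma_i\in\cS$ converge to $V$ in $L^2(B_{1/2})$. Constant fields,
and fields $\lambda_iV(\cdot-y_i)$ with $|y_i|\to\infty$, can only converge to
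constants. So for large $i$ we have $\sigma_i=\lambda_iV(\cdot-y_i)$ with bounded
$y_i$, and hence with bounded $\lambda_i$. Any limit point $(\lambda,y)$ satisfies
$\lambda V(\cdot-y)=V$ in $B_{1/2}$, which forces $(\lambda,y)=(1,0)$.

We call a ball $B=B_r(y)$ \emph{singular for $\eta$ with amplitude
$t\in\R\setminus\{0\}$} if
\[
 \Big\|\eta-t\,V\Big(\frac{\cdot-y}{r}\Big)\Big\|_B\le\kappa|t| .
\]

\begin{lemma}[Persistence of the singularity]\label{lem:chain}
There is $\delta_0=\delta_0(d,\eps,s)>0$ with the following property. Let
$0<\delta\le\delta_0$, and let $N$, $E$, $C_\delta$ be as in
Lemma~\ref{lem:approx}. Let $v\in W^{1,2}(B;\R^N)$, where the ball $B$ is singular
for $\nabla v_1$ with amplitude $t$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] $\displaystyle|t|\le\frac{C_\delta}{\delta}
\Big(\fint_BE(\nabla v)^s\,dx\Big)^{1/s}$.
\item[(b)] There is $x_*\in B$ such that $\nabla v_1\notin L^s(H\cap B_r(x_*))$
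for all small $r>0$ and all half-spaces $H$ with $x_*\in\partial H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $d/s<\eps$, we can fix $\theta\in(0,1/4]$ with
$\theta^{-\eps}\ge4\theta^{-d/s}$. Put $\eta=\nabla v_1$ and assume that (a) fails.
We construct singular balls $B^i$ of radius $r_i=\theta^ir_0$ with amplitudes
$t_i$ such that
\begin{equation}\label{eq:chain}
 B^0=B,\qquad t_0=t,\qquad B^{i+1}\subset\tfrac12B^i,\qquad
 |t_{i+1}|\ge2\theta^{-d/s}|t_i| .
\end{equation}

Suppose that $B^0,\dots,B^i$ have been found. By H\"older's inequality and the
failure of (a),
\[
 \|E(\nabla v)\|_{B^i}\le\theta^{-id/s}\Big(\fint_BE(\nabla v)^s\,dx\Big)^{1/s}
 \le\frac{\delta}{C_\delta}|t_i| .
\]
After a translation and a dilation of $x$ and $v$, which do not change the values
of the gradient, we may assume $B^i=B_1$. Below, $C$ depends only on $d$ and
$\eps$. We have $\|\eta\|_{B_1}\le C|t_i|$. So Lemma~\ref{lem:approx} provides
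$\sigma\in\cS$ with
\[
 \|\eta-\sigma\|_{B_{1/2}}\le C\delta|t_i| .
\]
For small $\delta_0$ it follows that
\[
 \|\sigma/t_i-V\|_{B_{1/2}}\le C\delta+2^{d/2}\kappa\le2^d\kappa .
\]
By \eqref{eq:kappa}, $\sigma=t_i\lambda V(\cdot-y)$ with $\lambda\ge1/2$ and
$|y|\le1/4$. Put $B^{i+1}=B_\theta(y)\subset B_{1/2}$ and
$t_{i+1}=\lambda\theta^{-\eps}t_i$. Then $\sigma=t_{i+1}V((\cdot-y)/\theta)$ and
$|t_{i+1}|\ge2\theta^{-d/s}|t_i|$. Moreover,
\[
 \|\eta-\sigma\|_{B^{i+1}}\le C\theta^{-d/2}\delta|t_i|\le\kappa|t_{i+1}|
\]
if $\delta_0$ is small. This completes the construction.

The balls shrink to a point $x_*$, and $B_{r_i/2}(x_*)\subset B^i$ by
\eqref{eq:chain}. Let $H$ be a half-space with $x_*\in\partial H$ and put
$A_i=H\cap B_{r_i/2}(x_*)$. Then $|A_i|=2^{-d-1}|B^i|$. Since $|V|\ge1$ in $B_1$
and $\kappa<2^{-d}$,
\[
 \|\eta\|_{A_i}\ge\big(1-2^{(d+1)/2}\kappa\big)|t_i|\ge\tfrac14|t_i| .
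\]
By H\"older's inequality and \eqref{eq:chain},
\[
 \int_{A_i}|\eta|^s\,dx\ge4^{-s}|A_i|\,|t_i|^s\ge4^{-s}2^{-d-1}|B|\,|t|^s\,2^{is}.
\]
The sets $A_i$ decrease and the right-hand side tends to infinity. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Take $\delta=\delta_0$, and take $N$ and $E$ from Lemma~\ref{lem:approx}. Put
$u=(u_1,\dots,u_N)$. By \eqref{eq:param}, $u\in W^{1,p}(\Omega;\R^N)$, and
$D_N(\nabla u)=0$ away from the origin. Let $u_0$ be a smooth map which equals $u$
near $\partial\Omega$. For $\Gamma\ge1$ define
\[
 W:=\Gamma\,(E^q)*\varrho_\tau+(1+|F|^2)^{p/2},
\]
where $\tau>0$ is so small that $\Gamma(\operatorname{Lip}(D_N)\tau)^q\le1$.

The function $E^q=(E^2)^{q/2}$ is polyconvex. By Lemma~\ref{lem:env}, $W$ is smooth
and polyconvex, satisfies \eqref{eq:growth}, and
\begin{equation}\label{eq:lower}
 W(F)\ge\Gamma E(F)^q+|F|^p .
\end{equation}
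Since $E\le D_N$, the first term of $W$ is at most $1$ on $\{D_N=0\}$. Hence
\[
 \cE_1\le\cF(u)\le A:=\int_\Omega\big(1+(1+|\nabla u|^2)^{p/2}\big)\,dx ,
\]
and $A$ does not depend on $\Gamma$. We have $\cE_1>0$ because $W\ge1$. As $p>2$,
the $2\times2$ minors are weakly continuous from $W^{1,p}$ to $L^{p/2}$. So $\cE_1$
is attained by the direct method.

Let $v\in u_0+W^{1,p}_0(\Omega;\R^N)$ satisfy $\cF(v)\le2\cE_1$, and extend it by
$u$ outside $\Omega$. There $\nabla v_1=V$ and $E(\nabla v)=0$. By
\eqref{eq:lower},
\[
 \int_\Omega|\nabla v|^p\,dx\le2A,\qquad
 \int_\Omega E(\nabla v)^q\,dx\le\frac{2A}{\Gamma}.
\]
The first bound gives $\|\nabla v_1-V\|_{B_R}\le CR^{-d/2}$ for $R\ge1$, with $C$
independent of $v$ and $\Gamma$. Since $d/2>\eps$, we can fix $R$, also independent
of $v$ and $\Gamma$, such that $CR^{-d/2}\le\kappa R^{-\eps}$. Because
$V=R^{-\eps}V(\cdot/R)$, the ball $B_R$ is singular for $\nabla v_1$ with amplitude
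$R^{-\eps}$.

By the second bound, alternative (a) of Lemma~\ref{lem:chain} would give
$R^{-\eps}\le C\Gamma^{-1/q}$, again with $C$ independent of $v$ and $\Gamma$. We
fix $\Gamma$ so large that this is false. Then (b) holds at some point $x_*$.

If $|x_*|\ge1$, the half-space $\{(x-x_*)\cdot x_*>0\}$ does not meet $\Omega$. In
this half-space $|\nabla v_1|\le1$, which contradicts (b). So $x_*\in\Omega$. Since
$s<q$, the gradient of $v$ is not in $L^q$ near $x_*$. In particular every
Lipschitz competitor has energy greater than $2\cE_1$.
\end{proof}

\section{Quasiconvex integrands and affine boundary data}

In Theorem~\ref{thm:poly} the singularity is induced by the boundary data. Affine
data cannot do this for a polyconvex integrand with $p>d$, by Jensen's inequality.
For quasiconvex integrands they can.

\begin{theorem}[Gap with zero boundary data]\label{thm:quasi}
Let $d\ge2$ and $d<p<q<\infty$. There exist $N$, a quasiconvex function
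$W\in C^\infty(\R^{N\times d})$ satisfying \eqref{eq:growth}, and a map
$\bar u\in W^{1,p}_0(\Omega;\R^N)$, smooth away from the origin, such that
\begin{equation}\label{eq:qgap}
 \cF(\bar u)<\cF(0)=\min\cF\big(W^{1,q}_0(\Omega;\R^N)\big).
\end{equation}
In particular, $W$ is not $W^{1,p}$-quasiconvex, and $\cF$ is not sequentially
weakly lower semicontinuous on $W^{1,p}(\Omega;\R^N)$. One can take
$N=d(d+1)/2$ in the same cases as in Theorem~\ref{thm:poly}.
\end{theorem}

For $q<dp/(d-1)$, Fonseca and Mal\'y~\cite{FM} proved lower semicontinuity when
$W^{1,q}$ maps converge weakly in $W^{1,p}$ to a $W^{1,q}$ map; see also
Kristensen~\cite{Kri}. The theorem shows that the assumption on the sequence cannot
be removed, even if $p>d$ and $q$ is arbitrarily close to $p$.

The proof rests on an estimate which holds for maps already known to have gradient
in $L^q$, and which fails for a cut-off of the singular map $u$.

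\begin{lemma}\label{lem:apriori}
There are a finite $N\le N_*$, with $N=N_*$ if $N_*<\infty$, and a constant $C_0$
such that
\begin{equation}\label{eq:apriori}
 \int_{\R^d}|\nabla v_1|^q\,dx\le C_0\int_{\R^d}D_N(\nabla v)^q\,dx
 \qquad\text{for all }v\in W^{1,q}(\R^d;\R^N).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda\ge4$ and $\delta\le\min\{\delta_0,1\}$, both to be chosen, and take
$N$ and $E$ from Lemma~\ref{lem:approx}. In this proof $C$ depends only on $d$ and
$\eps$, while $C'$ may also depend on $\Lambda$, $\delta$ and $C_\delta$. Put
$\eta=\nabla v_1$. We claim that
\begin{equation}\label{eq:sharp}
 M^\#\eta\le C\big(\Lambda^{-1}+\Lambda^{d/2}\delta\big)M_2\eta
 +C'M_s\big(E(\nabla v)\big).
\end{equation}
By translation and dilation it suffices to estimate the mean oscillation of $\eta$
on $B=B_{1/\Lambda}$ in terms of
\[
 m=\|\eta\|_{B_2}\qquad\text{and}\qquad
 e=\Big(\fint_{B_2}E(\nabla v)^s\,dx\Big)^{1/s}.
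\]
Lemma~\ref{lem:approx} gives $\sigma\in\cS$ with
$\Delta:=\|\eta-\sigma\|_{B_1}\le\delta m+C_\delta e$.

Suppose first that $\sigma$ is constant, or that $\sigma=\lambda V(\cdot-y)$ with
$|y|\ge1/2$. Then $\sup_{B_{1/4}}|\nabla\sigma|\le C\|\sigma\|_{B_1}\le C(m+\Delta)$.
Hence
\[
 \fint_B|\eta-\eta_B|\,dx\le C\Lambda^{-1}(m+\Delta)+2\Lambda^{d/2}\Delta .
\]

Otherwise $\sigma=tV(2(\cdot-y))$ with $t\ne0$ and $|y|<1/2$. If
$2^{d/2}\Delta\le\kappa|t|$, the ball $B_{1/2}(y)\subset B_1$ is singular for
$\eta$ with amplitude $t$. Alternative (b) of Lemma~\ref{lem:chain} is excluded
because $\eta\in L^q$. So $|t|\le C'e$. If $2^{d/2}\Delta>\kappa|t|$, then
$|t|\le C\Delta$. In both cases $\|\eta\|_{B_1}\le C|t|+\Delta\le C\Delta+C'e$, and
therefore
\[
 \fint_B|\eta-\eta_B|\,dx\le2\Lambda^{d/2}\|\eta\|_{B_1}
 \le C\Lambda^{d/2}\Delta+C'e .
\]
This proves \eqref{eq:sharp}.

Since $2<s<q$ and $\eta\in L^q$, inequalities \eqref{eq:FS} and \eqref{eq:sharp}
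give
\[
 \|\eta\|_{L^q}\le C(d,\eps,q)\big(\Lambda^{-1}+\Lambda^{d/2}\delta\big)\|\eta\|_{L^q}
 +C''\|E(\nabla v)\|_{L^q}
\]
with $C''$ independent of $v$. Choose first $\Lambda$ and then $\delta$ so that the
factor in front of $\|\eta\|_{L^q}$ on the right is at most $1/2$. This term is
finite and can be absorbed. It remains to recall that $E\le D_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Take $N$ and $C_0$ from Lemma~\ref{lem:apriori}. For $T>0$ put
\[
 G_T(F):=C_0D_N(F)^q+T-\min\{|F_1|^q,T\}\ge0 .
\]
By \eqref{eq:apriori}, $\fint_\Omega G_T(\nabla w)\,dx\ge T$ for all
$w\in W^{1,\infty}_0(\Omega;\R^N)$. Thus $QG_T(0)\ge T$. Define
\[
 W:=(QG_T)*\varrho_1+(1+|F|^2)^{p/2}.
\]
By Lemma~\ref{lem:env}, $W$ is smooth and quasiconvex, satisfies \eqref{eq:growth},
and $W(0)\ge T$. The growth condition makes $\cF$ continuous on $W^{1,q}$. So
quasiconvexity and density give the equality in \eqref{eq:qgap}.

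Since $QG_T\le G_T$, there is $C$ independent of $T$ such that
\[
 W(F)\le C\big(1+D_N(F)^q+|F|^p\big)+T-\min\big\{(|F_1|-1)_+^q,\,T\big\}.
\]
Let $\bar u=\chi\,(u_1,\dots,u_N)$, where $\chi\in C_0^\infty(\Omega)$ equals $1$
near the origin. Then $\nabla\bar u\in L^p$. The function $D_N(\nabla\bar u)$ is
bounded, since it vanishes near the origin. Hence, with another $C$ independent of
$T$,
\[
 \fint_\Omega W(\nabla\bar u)\,dx
 \le T+C-\fint_\Omega\min\big\{(|\nabla\bar u_1|-1)_+^q,\,T\big\}\,dx .
\]
Near the origin $|\nabla\bar u_1|=|x|^{-\eps}$, and $\eps q>d$. So the last
integral tends to infinity as $T\to\infty$. For large $T$ we obtain
$\cF(\bar u)<T|\Omega|\le\cF(0)$.

Finally, cover $\Omega$ up to a null set by disjoint balls
$B_{r_l}(y_l)\subset\Omega$ with $r_l\le1/i$. On each of them put
$w^i(x)=r_l\,\bar u((x-y_l)/r_l)$. Then $w^i\to0$ uniformly and weakly in
$W^{1,p}$, while $\cF(w^i)=\cF(\bar u)<\cF(0)$ for all $i$.
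\end{proof}

\end{document}
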